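# Fundamental Limits on the Representation of Signal Geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lower bounds for dimensionality reduction usually assume that the embedding reproduces distances numerically. Retrieval and classification need much less. Distances may pass through any increasing map, and often it is enough to tell near from far at one radius. The known proofs that the Johnson–Lindenstrauss (J-L) lemma is optimal do not cover such embeddings, because near and far pairs may be mapped arbitrarily close to each other.

In this paper we determine what this freedom is worth. For $Q$ queries and $Q$ database signals from high-dimensional Gaussian sources, we find the smallest margin at which $M$ dimensions can retain the signs of the inner products. It is asymptotically $\sqrt{2D(M)\ln Q}$, where $D(M)$ is the energy outside the leading $M$ principal components. Thus principal component truncation is optimal, including the constant, among all nonlinear and data-dependent representations. As a consequence, separating distance $r$ from distance $(1+\alpha)r$ can require $\Omega(\alpha^{-2}\ln Q)$ dimensions under every distance map. Likewise, the largest sign-rank of a partial $Q\times Q$ matrix with margin $\alpha$ is $\Theta(\alpha^{-2}\ln Q)$. Both statements hold for $Q^{-c}\le\alpha\le c$, with $c>0$ an absolute constant.

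## 1. Introduction

An embedding used for inference is judged by the decisions it supports. If a server only returns the database entries closest to a query, then only the order of the embedded distances matters. One may therefore hope to save many dimensions by giving up their values.

We show that this hope is unfounded. We allow the encoder to see all the data, to treat queries and database entries differently, and to use real numbers of unlimited precision. We ask only that it distinguish strongly correlated pairs from strongly anticorrelated ones. For Gaussian signals this task needs asymptotically as many dimensions as approximating all the inner products. For worst-case signals it needs as many as the J-L lemma provides, up to a constant factor.

### 1.1. Motivation

Boufounos, Rane and Mansour [10] proposed treating the *distance map* of an embedding as a design parameter. Their periodic embeddings represent a chosen range of distances accurately and saturate outside it. They observed that existing lower bounds take neither the distance map nor the chosen range into account. They asked for bounds that do, and for a rate-distortion theory of such representations.

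The obstacle is real. The optimality proofs for the J-L lemma [5, 20] round the embedded points to a net and count the possible outcomes. This needs a gap between near and far pairs *after* embedding, and a general distance map guarantees none.

Without the gap, dimensions can indeed be saved. The hard sets in [20] encode incidence patterns with $k\asymp\alpha^{-2}$ ones per row. Every such pattern is realized by half-spaces in dimension $2k+1$, however many signals there are [4]. So it is not clear in advance that the factors $\alpha^{-2}$ and $\ln Q$ must multiply.

### 1.2. Contributions

- We determine the asymptotically exact trade-off between dimension and margin for Gaussian sources with arbitrary covariances of large effective rank (Theorem 3.1). Below the threshold, every representation fails on almost all queries.
- For uniformly random unit vectors, we compute the sign-rank, the approximate rank and the ordinal embedding dimension up to a factor $1+o(1)$. The three coincide (Theorem 4.1).
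- We prove that the J-L dimension is necessary for preserving a single distance threshold. We also prove that the classical bound on sign-rank in terms of margin is tight for partial matrices (Theorem 4.3).
- We obtain a lower bound for every nondecreasing distance map. It shows that the number of measurements in the constructions of [10] has optimal order (Section 5).

### 1.3. Related Work

The J-L lemma [19] embeds $Q$ points with distortion $1+\alpha$ in $O(\alpha^{-2}\ln Q)$ dimensions. Alon [2] proved a lower bound within a factor $\ln(1/\alpha)$ of this, and Larsen and Nelson [20] removed that factor. Alon and Klartag [5] and Jain [18] completed the picture for all parameters. These results concern numerical approximation. Bangachev, Bresler, Kogan and Polyanskiy [6] study retrieval embeddings that retain a margin, and their lower bound weakens as the retained margin shrinks. Embeddings that only retain the order of sufficiently different distances were introduced in [3].

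The dimension needed to retain signs is called sign-rank. Random projection shows that margin $\alpha$ implies sign-rank $O(\alpha^{-2}\ln Q)$ [7]. The established lower-bound methods do not reach this product:

- Forster's spectral bound [11] never exceeds the inverse margin.
- Counting sign matrices [4] loses a logarithmic factor.
- Hatami, Hosseini and Meng [17] introduced a Borsuk–Ulam argument, later sharpened by Frick, Hosseini and Vasileuski [13]. It gives $\Omega(\ln Q)$ for partial matrices of constant margin. The topological index behind this method is $O(\ln^2Q)$ for every $Q\times Q$ matrix [12].

The papers [13, 17] are the closest to ours, and the idea of using topology against sign-rank comes from them. We apply topology to the continuum of possible queries, where the restriction of [12] does not arise. We then transfer the conclusion to a finite sample by counting order types, following Goodman and Pollack [14].

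The exact constant comes from Gromov's waist inequality [16], in the form proved by Akopyan and Karasev [1]. Lui, Ding, Huang and McCann [22] earlier used waist inequalities to bound the retrieval precision of continuous maps on a ball. Here the signal set is finite and the encoder has no regularity, so a suitable continuous map must first be constructed.

### 1.4. Notation

Signals lie in $\mathbb R^N$ and their representations in $\mathbb R^M$, with $M\ge1$. Norms are Euclidean, logarithms are natural, and $a_+=\max(a,0)$. We write $P$ for the orthogonal projection onto the first $M$ coordinates, and $P^\perp=I-P$.

### 1.5. Outline

Section 2 gives the definitions and the results we quote. Section 3 states the main theorem and explains its proof. Section 4 derives consequences for spherical and worst-case signal sets, and Section 5 applies them to particular designs. Section 6 discusses what remains open. The longer proofs are in the appendices.

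## 2. Definitions and Background

### 2.1. Embeddings and Distance Maps

**Definition 2.1** ([10]). Let $\mathcal S\subset\mathbb R^N$. A map $f:\mathcal S\to\mathcal W$ is a $(g,\delta,\epsilon)$ *embedding* if, for all $x,y\in\mathcal S$,
$$(1-\delta)g(\|x-y\|)-\epsilon\le d_{\mathcal W}(f(x),f(y))\le(1+\delta)g(\|x-y\|)+\epsilon .$$

We take $\mathcal W\subset\mathbb R^M$ and let $d_{\mathcal W}$ be any nondecreasing function of the Euclidean distance. This includes the normalized squared distance and the Hamming distance. The next definition keeps only the order information in such a guarantee.

**Definition 2.2.** A map $f:\mathcal S\to\mathbb R^M$ *separates $r$ from $R$* if, for all $x,y,y'\in\mathcal S$,
$$\|x-y\|\le r,\quad \|x-y'\|\ge R\quad\Longrightarrow\quad\|f(x)-f(y)\|<\|f(x)-f(y')\|.$$
It is *ordinal with relaxation $1+\alpha$* if $\|x'-y'\|>(1+\alpha)\|x-y\|$ always implies $\|f(x')-f(y')\|>\|f(x)-f(y)\|$.

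### 2.2. Sign Representations

Consider queries $x_1,\dots,x_Q$ and database signals $y_1,\dots,y_Q$ in $\mathbb R^N$.

**Definition 2.3.** An $M$-dimensional *representation* is any choice of vectors $u_1,\dots,u_Q,v_1,\dots,v_Q\in\mathbb R^M$. It *resolves* query $i$ at margin $\gamma>0$ if, for every $j$,
$$\langle x_i,y_j\rangle\ge\gamma\ \Rightarrow\ \langle u_i,v_j\rangle>0,\qquad \langle x_i,y_j\rangle\le-\gamma\ \Rightarrow\ \langle u_i,v_j\rangle<0. \tag{1}$$
It *approximates* query $i$ within $\gamma$ if $|\langle u_i,v_j\rangle-\langle x_i,y_j\rangle|<\gamma$ for every $j$.

The *sign-rank* $\mathrm{sr}_\gamma$ is the least dimension in which all queries can be resolved. The *approximate rank* $\mathrm{ar}_\gamma$ is the least dimension in which all can be approximated.

An approximated query is resolved, so $\mathrm{sr}_\gamma\le\mathrm{ar}_\gamma$. For unit vectors, $\mathrm{sr}_\gamma$ is the usual sign-rank of a partial sign matrix with margin $\gamma$.

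**Proposition 2.4.** *Suppose the signals are unit vectors and $0<\alpha<1$. If a map $f$ into $\mathbb R^M$ separates $\sqrt{2-2\alpha}$ from $\sqrt{2+2\alpha}$ on these signals, then $\mathrm{sr}_\alpha\le M+2$. This applies to every ordinal embedding with relaxation $1+\alpha$.*

*Proof.* Fix $i$. The values of $\|f(x_i)-f(y_j)\|^2$ for $\langle x_i,y_j\rangle\ge\alpha$ are all smaller than those for $\langle x_i,y_j\rangle\le-\alpha$. Choose $T_i$ strictly between the two groups, and set
$$u_i=\big(2f(x_i),\ T_i-\|f(x_i)\|^2,\ -1\big),\qquad v_j=\big(f(y_j),\ 1,\ \|f(y_j)\|^2\big).$$
Then $\langle u_i,v_j\rangle=T_i-\|f(x_i)-f(y_j)\|^2$, which gives (1). The last claim follows from $\sqrt{(1+\alpha)/(1-\alpha)}>1+\alpha$. ∎

### 2.3. Geometric and Probabilistic Tools

Our main tool says that every continuous map has a fiber whose neighborhoods are at least as large as those of the kernel of the principal component projection.

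**Theorem 2.5** (Waist inequality [1, Thm. 1.1]). *Let $\mu=\mathcal N(0,\mathrm{diag}(\lambda_1,\dots,\lambda_N))$ with $\lambda_1\ge\dots\ge\lambda_N>0$, and let $M<N$. For every continuous $F:\mathbb R^N\to\mathbb R^M$ there is $w\in\mathbb R^M$ such that, for all $r>0$,*
$$\mu\{x:\mathrm{dist}(x,F^{-1}(w))\le r\}\ \ge\ \mu\{x:\|Px\|\le r\}.$$

We also use five standard facts.

**(F1) Centerpoints** [23, Thm. 1.4.2]. Every finite nonempty multiset in $\mathbb R^M$ has a centerpoint. Every closed half-space containing this point contains at least a fraction $1/(M+1)$ of the multiset.

**(F2) Uniform sampling.** There is an absolute constant $C_0$ with the following property. Draw $n\ge2$ independent points from a distribution $\nu$ on $\mathbb R^N$. With probability at least $1-1/n$, every intersection $R$ of at most two half-spaces, open or closed, contains between
$$\tfrac12n\nu(R)-C_0N\ln n\qquad\text{and}\qquad2n\nu(R)+C_0N\ln n$$
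of the points. This follows from the relative Vapnik–Chervonenkis inequalities [9, Thm. 5.1], since these sets cut out $n^{O(N)}$ subsets of any $2n$ points.

**(F3) Sign patterns.** For $m\ge\ell\ge2$, any $m$ real polynomials of degree at most $d$ in $\ell$ variables take at most $(50dm/\ell)^\ell$ sign patterns in $\{-,0,+\}^m$ [23, Thm. 6.2.1]. Also, for an $n\times M$ matrix $V$ of rank $M$, the signs of the $M\times M$ minors determine the set $\{\mathrm{sign}(Vu):u\in\mathbb R^M\}$ [8, Ch. 3].

**(F4) Gaussian tails.** For standard normal $Z$ and $t\ge0$, we have $\Pr(|Z|\ge t)\le e^{-t^2/2}$. For $t\ge2$, we have $\Pr(Z\ge t)\ge e^{-t^2/2}/(4t)$. Let $X=\sum_ka_kZ_k^2$, with independent standard normal $Z_k$, $0\le a_k\le\lambda$ and $\sum_ka_k\le1$. Chebyshev's inequality and [21, Lemma 1] give
$$\Pr(|X-EX|>\tau)\le\frac{2\lambda}{\tau^2},\qquad\Pr\big(|X-EX|>2\sqrt{\lambda s}+2\lambda s\big)\le2e^{-s}.$$

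**(F5) The J-L lemma for inner products** [19]. Given $m\ge2$ vectors and $0<\beta<1/2$, there is a linear map $A$ into dimension $O(\beta^{-2}\ln m)$ such that $|\langle Aa,Ab\rangle-\langle a,b\rangle|\le\beta\|a\|\|b\|$ for all $a,b$ among them.

## 3. The Trade-off Between Dimension and Margin

### 3.1. Signal Model

Let the queries have law $\mathcal N(0,\Sigma_x)$ and the database signals have law $\mathcal N(0,\Sigma_y)$. All signals are independent, and both covariances are positive definite. Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $\Sigma_y^{1/2}\Sigma_x\Sigma_y^{1/2}$. We scale the signals so that $E\langle x,y\rangle^2=\sum_k\lambda_k=1$, and we set
$$D(M)=\sum_{k>M}\lambda_k .$$

The substitution $x\mapsto\Sigma_y^{1/2}x$, $y\mapsto\Sigma_y^{-1/2}y$ preserves every $\langle x,y\rangle$. After a further rotation we may therefore assume
$$x_i\sim\mu=\mathcal N(0,\mathrm{diag}(\lambda_1,\dots,\lambda_N)),\qquad y_j\sim\mathcal N(0,I).$$
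*Truncation* is the representation $u_i=Px_i$, $v_j=Py_j$. When $\Sigma_x=\Sigma_y$, it produces the same scores as principal component analysis.

### 3.2. Optimality of Truncation

The truncation error of one inner product has variance $D(M)$. For a typical query, its maximum over the database is about $\sqrt{2D(M)\ln Q}$. Our main result says that no representation does better, even if it only has to retain signs.

**Theorem 3.1.** *For every $\eta\in(0,1)$ there is $C=C(\eta)$ with the following property. Let $1\le M<N$, $\lambda_1\le1/C$, $Q\ge N^C$ and $\gamma>0$. With probability at least $1-\eta$, the following hold.*

*(a) If $\gamma^2\le2(D(M)-\eta)\ln Q$, then no $M$-dimensional representation resolves more than $\eta Q$ queries at margin $\gamma$.*

*(b) If $\gamma^2\ge2(D(M)+\eta)\ln Q$, then truncation approximates at least $(1-\eta)Q$ queries within $\gamma$.*

*(c) If $\gamma^2\ge2(D(M)+\eta)\ln Q$ and $\lambda_1\ln Q\le1/C$, then $\mathrm{ar}_\gamma\le M+C\ln Q$.*

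Part (a) is proved in Appendix A, and parts (b) and (c) in Appendix B. In (a), the representation is chosen after all the signals are known.

The theorem is an analogue, for signs, of the Eckart–Young theorem. It does not follow from a mean-square bound. Condition (1) says nothing about magnitudes, and near the threshold it involves only a polynomially small fraction of the pairs.

### 3.3. Structure of the Converse

Fix the vectors $v_j$. To each direction $z$ we associate the database signals most correlated with $z$, and we take a centerpoint of their representations.

If a query $x$ is sufficiently correlated with $z$, then nearly all these signals have inner product at least $\gamma$ with $x$. Any vector $u$ that resolves $x$ therefore has positive inner product with the centerpoint. A mean would not work here, because one exceptional $v_j$ could outweigh all the others. Interpolating the centerpoints gives a continuous map $F:\mathbb R^N\to\mathbb R^M$.

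By the waist inequality, a single fiber $F^{-1}(w)$ passes close to both $x$ and $-x$ for most $x$. Resolving such an $x$ would require both $\langle u,w\rangle>0$ and $\langle u,w\rangle<0$. So each fixed encoding of the database fails on most queries.

Finally, this argument uses only a small part of the database. That part has so few combinatorially distinct encodings that a union bound covers all of them.

## 4. Spherical and Worst-Case Signal Sets

### 4.1. Uniformly Distributed Signals

For a flat spectrum, $D(M)=1-M/N$. In this case the optimal dimension is also attained by a single Euclidean embedding that orders all the pairs.

**Theorem 4.1.** *Fix $\kappa\in(0,1)$. Let $Q\to\infty$ and $\alpha\to0$ with $\ln(1/\alpha)=o(\ln Q)$, and let*
$$N=(2\kappa+o(1))\,\alpha^{-2}\ln Q .$$
*Draw $Q$ queries and $Q$ database signals independently and uniformly from the unit sphere of $\mathbb R^N$. With probability tending to one, each of the following equals $(1-\kappa+o(1))N$:*

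1. *the sign-rank $\mathrm{sr}_\alpha$;*
2. *the approximate rank $\mathrm{ar}_\alpha$;*
3. *the least dimension of an ordinal embedding of the $2Q$ signals with relaxation $1+\alpha$.*

The proof is in Appendix C. For small $\kappa$, almost no dimensions can be removed. The choice $\kappa=1/2$ is the hardest, and it locates the worst case within a factor of four.

**Corollary 4.2.** *For $Q$ and $\alpha$ as in Theorem 4.1, the maximum of $\mathrm{sr}_\alpha$ over all unit signals, in any dimension, lies between $(\frac12-o(1))\alpha^{-2}\ln Q$ and $(2+o(1))\alpha^{-2}\ln Q$.*

The lower bound is the new part. The upper bound follows from a known convexity argument, included in Appendix C.

### 4.2. Optimality of the J-L Dimension for One Threshold

The next statement also covers fixed $\alpha$ and every signal dimension. Appendix D contains the proof.

**Theorem 4.3.** *There is an absolute constant $c>0$ such that the following hold whenever $N\ge1$ and $Q^{-c}\le\alpha\le c$.*

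*(a) There are $Q$ unit queries and $Q$ unit database signals in $\mathbb R^N$ with*
$$\mathrm{sr}_\alpha\ge c\min\{N,\ \alpha^{-2}\ln Q\}.$$

*(b) For every $r>0$ there is a set $\mathcal S\subset\mathbb R^N$ of at most $2Q$ signals such that every $f:\mathcal S\to\mathbb R^M$ separating $r$ from $(1+\alpha)r$ has*
$$M\ge c\min\{N,\ \alpha^{-2}\ln Q\}.$$

The identity map and the J-L lemma match both bounds up to a constant factor. In the worst case, one comparison at one radius thus costs as much as preserving every distance to the same relative accuracy.

## 5. Embedding Examples

### 5.1. Arbitrary Distance Maps

**Corollary 5.1.** *Let $N,Q,\alpha,r$ and $\mathcal S$ be as in Theorem 4.3(b). Let $g$ be nondecreasing, let $0\le\delta<1$ and $\epsilon\ge0$, and suppose that*
$$(1+\delta)g(r)+\epsilon<(1-\delta)g((1+\alpha)r)-\epsilon. \tag{2}$$
*Then every $(g,\delta,\epsilon)$ embedding of $\mathcal S$ has dimension at least $c\min\{N,\alpha^{-2}\ln Q\}$.*

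*Proof.* By (2) and the monotonicity of $g$, the embedding separates $r$ from $(1+\alpha)r$. ∎

Condition (2) says exactly that the guarantee of Definition 2.1 distinguishes the two distances. So the relevant quantity is the relative ambiguity in the signal space, which is the viewpoint advocated in [10]. The set $\mathcal S$ does not depend on $g$, and the bound applies even to a distance map tailored to the data.

### 5.2. Periodic and Universal Embeddings

The periodic embeddings of [10, Thm. 4.1] have $\delta=0$ and use $O(\epsilon^{-2}\ln Q)$ measurements. This order cannot be improved for any fixed nondecreasing $g$ that is nonconstant on $(0,\infty)$.

To see this, choose $0<d_0<d_1$ with $a=g(d_1)-g(d_0)>0$. For small $\epsilon$, divide $[d_0,d_1]$ geometrically into $\lfloor a/(3\epsilon)\rfloor$ intervals. On one of them $g$ increases by at least $3\epsilon$. Hence (2) holds for some $r$ with $\alpha=C_g\epsilon$, where $C_g\ge1$ depends only on $g$. Corollary 5.1 gives
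$$M=\Omega_g\big(\min\{N,\ \epsilon^{-2}\ln Q\}\big)\qquad\text{for }Q^{-c}\le\epsilon\le c/C_g .$$

For binary universal embeddings, changing the quantization step only rescales the argument of $g$. The implied constant is therefore the same for every step size.

### 5.3. Learned Embeddings

Definition 2.3 places no restriction on how the vectors are computed. Our bounds therefore apply to separately trained query and database encoders compared by inner product or cosine similarity. They hold even when the encoders are trained on the very signals used for testing. A learned bias for each database entry and a threshold for each query add at most two dimensions, as in Proposition 2.4.

## 6. Discussion and Conclusions

A distance map decides where an embedding spends its accuracy. Our results show that it cannot reduce the worst-case order of the dimension below what the most demanding range requires. For Gaussian signals, retaining only signs saves nothing to leading order.

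The results have four limitations.

1. They require $Q$ to exceed a large power of the dimension. Theorem 4.3 therefore does not reach $\alpha$ near $Q^{-1/2}$, where numerical approximation is fully understood [5, 18].
2. The worst-case constant in Corollary 4.2 is only known to lie in $[1/2,2]$.
3. Our sign matrices are partial, as is natural in approximate retrieval. We make no claim about total matrices.
4. The comparison rule must reduce to an inner product. This covers Euclidean and Hamming distances, but not arbitrary norms on the target.

The exact law also uses the symmetry of the window $(-\gamma,\gamma)$. An asymmetric window would model queries that care only about their very closest neighbors. Finding the exact trade-off for such windows is a natural next step toward the rate-distortion theory proposed in [10].

## Appendix A. Proof of Theorem 3.1(a)

Write $D=D(M)$ and $\tau=\eta/8$. Since $\gamma>0$, the hypothesis gives $8\tau<D\le1$. Set
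$$n=\lceil Q^{1-\tau}\rceil,\qquad t=\sqrt{2(1-2\tau)\ln Q},\qquad p=\Pr(Z\ge t),\qquad s=\sqrt{D-4\tau}.$$
By (F4), $np\ge Q^\tau/(4t)$. Since $2\le N\le Q^{1/C}$ and $\lambda_1\le1/C$, a large enough $C(\eta)$ ensures that $n\ge\max\{50,N\}$ and
$$Q^{-\tau^2/4}\le\frac1{8N},\qquad np>8C_0N^2\ln n, \tag{3}$$
$$\frac{8\lambda_1}{\tau^2}\le\frac\eta2,\qquad nN^2\ln n\le\frac{\eta^2Q}4,\qquad\frac1n+e^{-\eta^2Q/4}\le\eta. \tag{4}$$
We use only the database signals $y_1,\dots,y_n$.

**Step 1: A property of the database.** For a unit vector $z$, let
$$J(z)=\{j\le n:\langle z,y_j\rangle\ge t\}.$$
Call $x$ *aligned* with $z$ if $\|x\|\le2$ and $\langle x,z\rangle\ge s$. We claim that, with probability at least $1-1/n$, every $J(z)$ is nonempty and every aligned pair satisfies
$$\#\{j\in J(z):\langle x,y_j\rangle<\gamma\}<\frac{|J(z)|}{N}. \tag{5}$$

Fix an aligned pair and write $x=\langle x,z\rangle z+x'$. If $\langle z,y\rangle\ge t$ and $\langle x,y\rangle<\gamma$, then $\langle x',y\rangle<-(st-\gamma)$. Moreover,
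$$st-\gamma\ge\sqrt{2\ln Q}\,\big(\sqrt{D-6\tau}-\sqrt{D-8\tau}\big)\ge\tau\sqrt{2\ln Q}.$$
For standard Gaussian $y$, the variable $\langle x',y\rangle$ is independent of $\langle z,y\rangle$ and has variance at most $4$. Therefore
$$\Pr\big(\langle z,y\rangle\ge t,\ \langle x,y\rangle<\gamma\big)\le p\,Q^{-\tau^2/4}\le\frac p{8N}.$$

On the event in (F2), and using (3), we get simultaneously for all $z$
$$|J(z)|\ge\frac{np}2-C_0N\ln n>\frac{3np}8 .$$
On the same event, $N$ times the left side of (5) is at most $np/4+C_0N^2\ln n<3np/8$. This proves the claim. Fix a database with this property for the rest of the proof.

**Step 2: A continuous map from an arbitrary encoding.** Let $V$ be any $n\times M$ matrix, with rows $v_1,\dots,v_n$. Call $u\in\mathbb R^M$ a *witness* for $x\in\mathbb R^N$ if (1) holds for $x$ and $u$ for all $j\le n$. Let $\mathcal G(V)$ be the set of $x$ that have a witness. It is a union of cells of a finite hyperplane arrangement, so it is measurable. If $u$ is a witness for $x$, then $-u$ is a witness for $-x$.

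Let $b(z)$ be a centerpoint of the multiset $\{v_j:j\in J(z)\}$. Suppose $u$ is a witness for $x$, and $x$ is aligned with $z$. By (5), the fraction of $j\in J(z)$ with $\langle u,v_j\rangle\le0$ is less than $1/N\le1/(M+1)$. In particular $u\ne0$. By (F1), the closed half-space $\{\langle u,\cdot\rangle\le0\}$ cannot contain the centerpoint, so
$$\langle u,b(z)\rangle>0. \tag{6}$$

Choose a finite $(\tau/4)$-net $\{z_\ell\}$ of the unit sphere. Define the continuous map $F:\mathbb R^N\to\mathbb R^M$ by
$$F(\rho z)=\rho\sum_\ell\Big(\frac\tau2-\|z-z_\ell\|\Big)_+\,b(z_\ell),\qquad\rho\ge0,\ \|z\|=1.$$
Suppose $\|x\|\le2$ and $\langle x,z\rangle\ge\sqrt{D-2\tau}$. Every $z_\ell$ with positive weight satisfies $\langle x,z_\ell\rangle\ge\sqrt{D-2\tau}-\tau\ge s$. At least one weight is positive. So (6) gives
$$\langle u,F(\rho z)\rangle>0\quad\text{for every }\rho>0\text{ and every witness }u\text{ for }x. \tag{7}$$

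**Step 3: Most queries have no witness.** Let $w$ be given by Theorem 2.5 for the map $F$, and put
$$\mathcal T=\Big\{x:\ \big|\|x\|^2-1\big|\le\tau,\quad\mathrm{dist}(x,F^{-1}(w))^2\le1-D+\tau\Big\}.$$
Under $\mu$ we have $E\|x\|^2=1$ and $E\|Px\|^2=1-D$. Theorem 2.5 and (F4) therefore give $\mu(\mathcal T)\ge1-4\lambda_1/\tau^2$.

Let $x\in\mathcal T$, and let $\zeta$ be a nearest point to $x$ in the closed set $F^{-1}(w)$. Then
$$\|x-\zeta\|^2\le\|x\|^2-(D-2\tau).$$
In particular $\zeta\ne0$. Write $\zeta=\rho z$ with $\rho>0$ and $\|z\|=1$. Expanding the square gives
$$\langle x,z\rangle\ge\frac{\rho^2+D-2\tau}{2\rho}\ge\sqrt{D-2\tau}.$$
By (7), every witness $u$ for $x$ satisfies $\langle u,w\rangle=\langle u,F(\zeta)\rangle>0$.

If $-x$ also lies in $\mathcal T$, the same argument gives $\langle-u,w\rangle>0$, which is impossible. Hence $\mathcal G(V)$ is disjoint from $\mathcal T\cap(-\mathcal T)$. By the symmetry of $\mu$ and (4),
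$$\mu(\mathcal G(V))\le\frac{8\lambda_1}{\tau^2}\le\frac\eta2\qquad\text{for every }V. \tag{8}$$

**Step 4: All encodings at once.** The set $\mathcal G(V)$ depends only on the column space of $V$, and it can only grow when that space grows. Since $n\ge M$, it suffices to consider matrices of rank $M$.

By (F3), $\mathcal G(V)$ is then determined by the signs of the $\binom nM$ maximal minors of $V$. These are polynomials of degree $M$ in $nM$ variables. Repeat some of them to obtain a list of $n^{M+1}$ polynomials. By (F3) again, the number of distinct sets $\mathcal G(V)$ is at most
$$(50n^M)^{nM}\le n^{nN^2}\le e^{\eta^2Q/4}.$$

This family of sets depends only on the database, and the queries are independent of it. By (8) and Hoeffding's inequality, a given set contains more than $\eta Q$ queries with probability at most $e^{-\eta^2Q/2}$. So, except with probability $e^{-\eta^2Q/4}$, none of the sets does.

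Every query resolved by a representation lies in $\mathcal G(V)$, where $V$ consists of its first $n$ database vectors. Adding the failure probability of Step 1 and using (4) completes the proof. ∎

## Appendix B. Proof of Theorem 3.1(b) and (c)

Again write $D=D(M)$ and $\tau=\eta/8$. Let
$$e_{ij}=\langle P^\perp x_i,y_j\rangle,\qquad\gamma_0=\sqrt{2(D+4\tau)\ln Q}.$$
Then $e_{ij}$ is the truncation error, and the hypothesis gives $\gamma-\gamma_0\ge2\tau\sqrt{\ln Q}$.

Call row $i$ *typical* if $\|P^\perp x_i\|^2\le D+\tau$. Call an entry *large* if $|e_{ij}|\ge\gamma_0$. Given a typical $x_i$, the entries of its row are independent centered Gaussians. Each is large with probability at most
$$Q^{-(D+4\tau)/(D+\tau)}\le Q^{-1-\tau}.$$

**Part (b).** A row is atypical or contains a large entry with probability at most $2\lambda_1/\tau^2+Q^{-\tau}$. This is at most $\eta^2/2$ for large $C$. By Markov's inequality, more than $\eta Q$ rows do so with probability at most $\eta/2$. Every other query is approximated within $\gamma$.

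**Part (c).** Let $K=\lceil2/\tau\rceil$. Apply (F4) with $s=2\ln Q$, and use $\lambda_1\ln Q\le1/C$. It follows that all rows are typical, except with probability $2/Q$.

A typical row has at least $K$ large entries with probability at most $Q^KQ^{-K(1+\tau)}\le Q^{-2}$. Each of its entries exceeds $4\sqrt{\ln Q}$ in absolute value with probability at most $Q^{-4}$. Hence, except with probability $4/Q\le\eta/2$,
$$\text{each row has fewer than }K\text{ large entries, and all }|e_{ij}|\le4\sqrt{\ln Q}. \tag{9}$$
This argument uses no independence between different rows.

Let $E_i\in\mathbb R^Q$ contain the large entries of row $i$, with zeros elsewhere. Then $\|E_i\|\le4\sqrt{K\ln Q}$. Apply (F5), with $\beta=\tau/(4\sqrt K)$, to the vectors $E_i$ and the standard basis $h_1,\dots,h_Q$. Set
$$u_i=(Px_i,\ AE_i),\qquad v_j=(Py_j,\ Ah_j).$$
The dimension is $M+O_\eta(\ln Q)$. Every error is at most $\gamma_0+\tau\sqrt{\ln Q}<\gamma$. ∎

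## Appendix C. Proofs of Theorem 4.1 and Corollary 4.2

Write the signals as $s_i=z_i/\|z_i\|$, where $z_1,\dots,z_{2Q}$ are independent with law $\mathcal N(0,I/N)$. The assumptions give $\ln N=o(\ln Q)$ and $\sqrt{\ln Q/N}=\Theta(\alpha)=o(1)$. By (F4), with probability tending to one,
$$\|z_i\|^2=1+O(\alpha)\quad\text{and}\quad\langle z_i,z_j\rangle=O(\alpha)\qquad\text{for all }i\ne j. \tag{10}$$
Hence $\langle s_i,s_j\rangle=\langle z_i,z_j\rangle+O(\alpha^2)$. Fix a small $\eta>0$. Implied constants may depend on $\kappa$ and $\eta$.

**Lower bound.** Apply Theorem 3.1(a) with
$$x_i=z_i,\qquad y_j=\sqrt N\,z_{Q+j},\qquad M=\lfloor(1-\kappa-2\eta)N\rfloor,\qquad\gamma^2=2(\kappa+\eta)\ln Q .$$
Here $\gamma^2/N=(1+\eta/\kappa+o(1))\alpha^2$. So for large $Q$, every pair with $|\langle x_i,y_j\rangle|\ge\gamma$ has $|\langle s_i,s_{Q+j}\rangle|\ge\alpha$, with the same sign.

A representation that resolves the unit signals at margin $\alpha$ thus resolves the Gaussian signals at margin $\gamma$. Therefore $\mathrm{sr}_\alpha>M$ with probability at least $1-\eta-o(1)$. Since $\eta$ is arbitrary, the lower bound on $\mathrm{sr}_\alpha$ follows. The other two lower bounds follow from $\mathrm{sr}_\alpha\le\mathrm{ar}_\alpha$ and Proposition 2.4.

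**Upper bound.** Now let $M=\lceil(1-\kappa+\eta)N\rceil$, so that $D(M)\le\kappa-\eta$. The proof of (9) applies, with $2Q$ in place of $Q$, to the array $\sqrt N\langle P^\perp z_i,z_j\rangle$ with $i\ne j$. Its threshold satisfies
$$\gamma_0^2/N\le\big(1-\eta/(2\kappa)+o(1)\big)\alpha^2 .$$
So there is a fixed $\theta\in(0,1/3)$ for which the following hold with probability tending to one:

- All the numbers $\langle P^\perp z_i,z_j\rangle$, $i\ne j$, are $O(\alpha)$.
- For each $i$, fewer than $K$ of them exceed $(1-3\theta)\alpha$ in absolute value.
- $\|Pz_i\|^2=M/N+O(\alpha)$ for all $i$, by (F4).

Define a symmetric matrix $E$ as follows. Off the diagonal, keep $\langle P^\perp z_i,z_j\rangle$ if it exceeds $(1-3\theta)\alpha$ in absolute value, and put zero otherwise. On the diagonal, put
$$E_{ii}=M/N+B\alpha-\|Pz_i\|^2 .$$
For a large constant $B$, this matrix is diagonally dominant with positive diagonal. It is therefore the Gram matrix of vectors $w_i$ with $\|w_i\|^2=O(\alpha)$.

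Apply (F5) to the $w_i$ with a small constant $\beta$, and rescale each image to its original length. This gives vectors $w_i'$ in dimension $O(\ln Q)$ with $\|w_i'\|=\|w_i\|$ and
$$|\langle w_i',w_j'\rangle-E_{ij}|\le4\beta\|w_i\|\|w_j\|\le\theta\alpha .$$

Set $f(s_i)=(Pz_i,w_i')$. The dimension is $M+o(N)$, and every image has squared norm $\rho=M/N+B\alpha$. For large $Q$ and all $i\ne j$,
$$|\langle f(s_i),f(s_j)\rangle-\langle s_i,s_j\rangle|\le(1-\theta)\alpha .$$
This bounds $\mathrm{ar}_\alpha$ and $\mathrm{sr}_\alpha$. It also gives
$$\Big|\,\|f(s_i)-f(s_j)\|^2-\|s_i-s_j\|^2-(2\rho-2)\Big|\le2(1-\theta)\alpha. \tag{11}$$

By (10), all nonzero squared distances between signals are $2+O(\alpha)$. If two such distances have ratio greater than $1+\alpha$, their squares differ by at least $(4-o(1))\alpha$. By (11), $f$ preserves their order. Also $f$ is injective, because $\|f(s_i)-f(s_j)\|^2=2M/N+O(\alpha)$ for $i\neq j$. So $f$ is ordinal with relaxation $1+\alpha$. Letting $\eta\to0$ proves Theorem 4.1. ∎

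**Proof of Corollary 4.2.** For the lower bound, take $\kappa=1/2$ in Theorem 4.1.

For the upper bound we use a convex hull argument, in the spirit of [5, 6]. Let
$$\mathcal U=\{z/\|z\|:\ z\in\mathrm{conv}\{\pm y_j\},\ \|z\|\ge\alpha\}.$$
Its Gaussian width is at most $\sqrt{2\ln(2Q)}/\alpha$. For a standard Gaussian $M\times N$ matrix $A$, Gordon's inequality [15] says that $E\min_{z\in\mathcal U}\|Az\|$ is at least $M/\sqrt{M+1}$ minus this width. So if $M\ge1+2\alpha^{-2}\ln(2Q)$, some matrix $A$ has no zero on $\mathcal U$. Set $v_j=Ay_j$.

For query $i$, consider the convex hull of the vectors $\mathrm{sign}(\langle x_i,y_j\rangle)\,y_j$ with $|\langle x_i,y_j\rangle|\ge\alpha$. All its points have norm at least $\alpha$, so its image under $A$ avoids the origin. A hyperplane separating that image from the origin gives $u_i$. ∎

## Appendix D. Proof of Theorem 4.3

**Part (a).** Let $C_1$ be the constant of Theorem 3.1 for $\eta=1/8$. Set
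$$N'=\min\Big\{N,\Big\lfloor\frac{\ln Q}{108\,\alpha^2}\Big\rfloor\Big\},\qquad Q'=\min\{Q,\lfloor e^{N'}\rfloor\}.$$
If $N'$ is below a suitably large absolute constant, the claim follows from $\mathrm{sr}_\alpha\ge1$ by taking $c$ small. So assume that $N'$ is large.

The hypothesis gives $N'\le Q^{2c}\ln Q$ and $Q\ge c^{-1/c}$. For small $c$ it follows that $(N')^{C_1}\le Q$, and hence that $(N')^{C_1}\le Q'$. Apply Theorem 3.1(a) in dimension $N'$, with $Q'$ signals of each kind and
$$\lambda_k=1/N',\qquad M=\lfloor N'/2\rfloor,\qquad\gamma^2=\tfrac34\ln Q'.$$
With probability at least $7/8$ we have $\mathrm{sr}_\gamma>N'/2$.

By (F4) with $s=2N'$, all $\|x_i\|\le3$ and all $\|y_j\|\le3\sqrt{N'}$, except with probability $4e^{-N'}$. Fix an outcome with both properties and normalize the signals. A pair with $|\langle x_i,y_j\rangle|\ge\gamma$ now has squared inner product at least
$$\frac{\gamma^2}{81N'}=\frac{\ln Q'}{108N'}\ge\min\Big\{\alpha^2,\frac1{216}\Big\}=\alpha^2 .$$
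So the unit signals have $\mathrm{sr}_\alpha>N'/2$. Regard them as vectors in $\mathbb R^N$, and repeat signals to obtain $Q$ of each kind.

**Part (b).** Scale these unit signals by $r/\sqrt{2-2\alpha}$. Pairs whose inner product was at least $\alpha$ are now at distance at most $r$. Pairs whose inner product was at most $-\alpha$ are at distance greater than $(1+\alpha)r$. By Proposition 2.4, any map separating $r$ from $(1+\alpha)r$ has
$$3M\ge M+2\ge\mathrm{sr}_\alpha .$$
Dividing $c$ by three completes the proof. ∎
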